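# Whitney stratified sets without Whitney triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit compact Whitney stratified set in $\mathbb R^5$, homeomorphic to $S^3$, that has no triangulation or cell decomposition whose open cells form a Whitney stratification. This settles the Whitney triangulation problem negatively. Counterexamples exist in every dimension $\ge3$ and in no smaller dimension. The same construction disproves Goresky's conjecture on Whitney homology, for which both surjectivity and injectivity fail. It also gives a counterexample to the smooth Whitney fibering conjecture as stated below.

## 1. Introduction

### The problems and the known results

Goresky proved that every Whitney stratified set can be triangulated [G1]. A *Whitney triangulation* is a triangulation whose open simplices themselves form a Whitney stratification. *Whitney cellulations* are defined in the same way.

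**(T)** *Does every Whitney stratified set have a Whitney triangulation, or at least a Whitney cellulation?*

Łojasiewicz and Thom posed the triangulation problem for semianalytic and subanalytic sets. Shiota solved it for semialgebraic sets [Sh], and Czapla for sets definable in any o-minimal structure [Cz]. To my knowledge these are the best previous results. For the general smooth problem see [Mu, Tr].

Goresky [G2] defined the set $WH_j(X)$ of cobordism classes of Whitney stratified $j$-cycles in a Whitney stratified set $X$. He proved that $WH_j(X)\to H_j(X;\mathbb Z)$ is bijective when $X$ is a manifold with one stratum, and he proved the cohomological analogue for all $X$. The remaining statement is known as Goresky's homology conjecture (see [Mu]).

**(G)** *The map $WH_j(X)\to H_j(X;\mathbb Z)$ is bijective for every Whitney stratified set $X$.*

Whitney's fibering conjecture for analytic varieties was proved by Parusiński and Păunescu [PP], who construct a suitable stratification. Its smooth version concerns a given stratification.

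**(F)** *Near each point of a stratum $S$ of a Whitney stratified set, there is a local trivialization along $S$ whose leaves are $C^1$ submanifolds, with tangent planes converging to $T_xS$ as one approaches any $x\in S$.*

### New results

For $z\in\mathbb R^2$ put $t=1-|z|^2$. Let $Y\subset\mathbb R^2\times\mathbb R^3$ be the set of $(z,w)$ satisfying
$$t>0,\qquad |w|=t^6,\qquad w_1\sin\frac{z_1}{t^4}+w_2\sin\frac{z_2}{t^4}+w_3\Big(1+\cos\frac{z_1}{t^4}+\cos\frac{z_2}{t^4}\Big)=0 .$$
Our basic example is $Y\cup(S^1\times0)$. It is the case $n=3$ of the following theorem.

**Theorem A.** *For each $n\ge3$ there is a compact set $A\subset\mathbb R^{n+2}$, homeomorphic to $S^n$, with the following properties.*

1. *It has a stratification by two real-analytic strata satisfying Whitney's condition (b) and Verdier's condition (w).*
2. *In every $C^1$ Whitney stratification of $A$, some component of a stratum has infinite fundamental group.*

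*In particular, $A$ has no Whitney triangulation and no Whitney cellulation, whether or not these are required to refine the given strata.*

**Theorem B.**

1. *For each $j\ge2$ there is a compact Whitney stratified set $X$ of dimension $j+1$ such that $H_j(X;\mathbb Z)=\mathbb Z$ and $WH_j(X)\to H_j(X;\mathbb Z)$ is zero.*
2. *There is a compact Whitney stratified set $X\subset\mathbb R^6$, homeomorphic to $S^4$, such that $WH_2(X)$ is uncountable.*

**Theorem C.** *The set in Theorem B(2) has two smooth strata, of dimensions 2 and 4, satisfying (b) and (w). Statement (F) fails at every point of its 2-dimensional stratum.*

**Theorem D.** *Every compact smooth Whitney stratified set of dimension at most 2 has a Whitney triangulation refining its strata.*

A proof of the smooth fibering conjecture was published by Murolo, du Plessis and Trotman [MPT]. Theorem C contradicts that conjecture in the form (F). I have not had access to the text of [MPT], so I do not identify the step or difference of formulation responsible. The proof of Theorem C uses only Lemmas 2–4 and §6.1, and can be checked directly.

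### The idea

Our construction resembles the approach of Ayala, Francis and Tanaka [AFT]: unzip a stratum into a boundary, and study links *in families*. Their conical smoothness makes such families extend over the boundary of the unzipped space. Whitney stratified sets are conically smooth as abstract spaces [NV], but a Whitney embedding need not respect this structure.

Our set is abstractly the standard pair $S^m\subset S^{m+2}$, whose unzipping is $D^{m+1}\times S^1$. We embed it using a family of link circles, classified by a map from the open disc to $S^2\subset BSO(2)$. This map has no limit at the boundary. Whitney's conditions do not detect this, because the circles are very small.

A simplex having a piece of $S^m$ as a facet would trivialize the family with bounded derivative. A quantitative form of the Euler class obstruction forbids that. This step is the familiar argument by bounded primitives and isoperimetry (compare [Gr]).

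## 2. Conventions

A *$C^r$ Whitney stratification* of a closed subset of $\mathbb R^N$ is a locally finite partition into $C^r$ submanifolds such that any two distinct strata $S,T$ satisfy:

**(b)** If $x_i\in S$ and $y_i\in T$ converge to $p\in S$, if $T_{y_i}T\to\tau$, and if the lines $\mathbb R(y_i-x_i)$ converge to $\ell$, then $\ell\subset\tau$.

This condition is invariant under $C^1$ changes of coordinates. It implies condition **(a)**: $T_pS\subset\tau$ (see [Ma]). Condition **(w)** says that, locally, each unit vector of $T_xS$ lies within $C|x-y|$ of $T_yT$.

The stratifications we construct satisfy the frontier condition. Our nonexistence results do not assume it.

**Lemma 1.** *Each point $p$ of a stratum $S$ has a neighbourhood meeting only $S$ and strata of larger dimension. In particular, strata of maximal dimension are open in the stratified set.*

*Proof.* Suppose $p\in\overline T$ with $T\neq S$. Use a chart in which $S$ is linear. Take $y_i\to p$ in $T$, and let $x_i$ be the orthogonal projection of $y_i$ to $S$. After passing to a subsequence, (a) and (b) give $\tau\supset T_pS\oplus\ell$. Hence $\dim T>\dim S$. Now use local finiteness. ∎

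We will twice use the fact that a proper local diffeomorphism from a nonempty manifold to a convex open set is a covering, and so has a section.

## 3. The examples

Fix $m\ge1$. Write points of $\mathbb R^{m+1}\times\mathbb R^3$ as $(z,w)$, and identify $\mathbb R^{m+1}$ with $E=\mathbb R^{m+1}\times0$. Let $B\subset E$ be the open unit ball and $\Sigma$ its boundary sphere. Put
$$t=1-|z|^2,\qquad z'=(z_1,z_2),\qquad \operatorname{pr}(z,w)=z,\qquad \pi(z,w)=z'.$$

Define $G=F/|F|:\mathbb R^2\to S^2$, where
$$F(\xi)=(\sin\xi_1,\ \sin\xi_2,\ 1+\cos\xi_1+\cos\xi_2).$$
This is a standard map, used for instance in [QWZ]. When both sines vanish, the last coordinate is $3$, $1$ or $-1$, so $F$ has no zeros.

The map $G$ descends to $\mathbb T^2=\mathbb R^2/(2\pi\mathbb Z)^2$. There, $(0,0,-1)$ has exactly one preimage, the point where both cosines equal $-1$. This is a regular point. Hence $G:\mathbb T^2\to S^2$ has degree $\pm1$.

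Let $k$ be a smooth function on $(0,1]$ satisfying
$$c\,t^{-4}\le k(t)\le C\,t^{-4},\qquad -C\,t^{-5}\le k'(t)\le0. \tag{1}$$
Here and below, $c$ and $C$ are positive constants depending only on $k$. For Theorems A and B(1) take $k(t)=t^{-4}$. A second choice is made in §6.

On $B$ define
$$\Phi(z)=k(t)\,z'\in\mathbb R^2,\qquad g=G\circ\Phi .$$
Since $|dt|\le2$, we have
$$|D\Phi|\le Ct^{-5},\qquad |Dg|\le Ct^{-5}. \tag{2}$$
Set
$$Y=\{(z,w): z\in B,\ |w|=t^6,\ w\cdot g(z)=0\},\qquad A=\Sigma\cup Y,\qquad A^+=A\cup B .$$

The projection $Y\to B$ is a smooth circle bundle, and $Y$ is real-analytic when $k$ is. Since $B$ is contractible, the plane bundle $g^\perp$ has a smooth orthonormal frame $e_1,e_2$. The map
$$(z,\theta)\longmapsto\big(z,\ t^6(e_1\cos\theta+e_2\sin\theta)\big)$$
extends continuously to $\overline B\times S^1\to A$. It collapses exactly the circles over $\Sigma$. The map $(z,\theta)\mapsto(z,\sqrt t\,e^{i\theta})$ onto $S^{m+2}$ makes the same identifications. Therefore
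$$A\cong S^{m+2},\qquad \pi_1(Y)=\mathbb Z,$$
and any fibre of $Y\to B$ generates $\pi_1(Y)$.

For $x\in\Sigma$ and $y=(z,w)\in A^+$, we have $t\le2(1-|z|)\le2|y-x|$. Hence
$$|w|\le 64\,|y-x|^6. \tag{3}$$
So all limits of secants $xy$, as $|y-x|\to0$, lie in $E$. In particular:

$(\ast)$ *If a $C^1$ submanifold contained in $A^+$ passes through $p\in\Sigma$, then its tangent space at $p$ lies in $E$.*

**Lemma 2.** *The stratifications $\{\Sigma,Y\}$ of $A$ and $\{\Sigma,Y,B\}$ of $A^+$ satisfy (b) and (w).*

*Proof.* Neither of $Y$ and $B$ meets the closure of the other, and the pair $(\Sigma,B)$ is clear. Let $y=(z,w)\in Y$ and $v\in E$, and put
$$\dot w=6t^{-1}dt(v)\,w-(w\cdot Dg(v))\,g .$$
Differentiating the equations $|w|^2=t^{12}$ and $w\cdot g=0$ shows that $(v,\dot w)\in T_yY$. By (2), $|\dot w|\le Ct|v|$.

Since $t\le2|y-x|$ for $x\in\Sigma$, this proves (w). It also shows that every limit of tangent planes of $Y$ at a point of $\Sigma$ contains $E$. Together with (3), this proves (b). ∎

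## 4. The obstruction

Let $N=\{(\xi,u)\in\mathbb R^2\times S^2: u\cdot G(\xi)=0\}$.

**Lemma 3.** *There is a smooth 1-form $\lambda$ on $N$ such that*
$$d\lambda=d\xi_1\wedge d\xi_2,\qquad |\lambda(\dot\xi,\dot u)|\le C(|\dot\xi|+|\dot u|).$$

*Proof.* The quotient $\overline N=N/(2\pi\mathbb Z)^2$ is a compact 3-manifold. The composite $\overline N\to\mathbb T^2\xrightarrow{G}S^2$ factors through
$$\{(n,u)\in S^2\times S^2:n\cdot u=0\}\cong SO(3).$$
Since $H^2(SO(3);\mathbb R)=0$, the composite induces zero on $H^2(\,\cdot\,;\mathbb R)$. But $G$ has nonzero degree, so it induces an isomorphism on this group. Thus $d\xi_1\wedge d\xi_2$ is exact on $\overline N$. Any primitive is bounded, by compactness. Pull one back to $N$. ∎

**Lemma 4.** *Let $L\ge1$ and $0<s\le1$. Let $D\subset\mathbb R^2$ be a closed disc with centre $x_0$ and radius $R=s/(8L)$. Suppose $f=(z,w):D\to Y$ is a $C^1$ map with*
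$$\pi\circ f=\mathrm{id}_D,\qquad |Df|\le L,\qquad t(f(x_0))=s.$$
*Suppose also that one of the following holds:*

- *(i) the coordinates $z_3,\dots,z_{m+1}$ of $f$ are constant (no condition if $m=1$);*
- *(ii) $k$ is constant on $[3s/4,\,5s/4]$.*

*Then $s\ge c/L^2$.*

*Proof.* On $D$ we have $|t-s|\le2LR=s/4$.

In case (i), the derivative of $\Phi\circ z$ at $x$ is $kI-2k'xx^{\mathsf T}$. Its determinant is $k(k-2k'|x|^2)\ge k^2$. In case (ii), the derivative is $kI$. So in both cases the Jacobian of $\Phi\circ z$ is at least $cs^{-8}$.

Consider the $C^1$ map
$$h=\big(\Phi\circ z,\ w/|w|\big):D\to N.$$
By (2), its first component has derivative at most $CLs^{-5}$. Its second component has derivative at most $L/|w|\le CLs^{-6}$. Stokes' theorem and Lemma 3 give
$$cR^2s^{-8}\le\int_D h^*(d\xi_1\wedge d\xi_2)=\int_{\partial D}h^*\lambda\le CRLs^{-6}.$$
Thus $R\le CLs^2$. Substituting $R=s/(8L)$ gives the result. ∎

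## 5. Triangulations, and cycles of codimension one

**Proposition 5.** *Let $Z\subset A^+$ be a closed set with a $C^1$ Whitney stratification whose strata have dimension at most $m+1$. Then $\Sigma\cap\overline{Z\cap Y}$ is nowhere dense in $\Sigma$.*

No compatibility with the strata of $A^+$ is assumed.

*Proof.* Suppose this closed set contains a nonempty open subset $U$ of $\Sigma$. Then $U\subset Z$. Choose a stratum $S$ of largest dimension among those meeting $U$, and choose $p\in S\cap U$. By Lemma 1, $S$ contains a neighbourhood of $p$ in $\Sigma$. So $\dim S$ is $m$ or $m+1$.

*Claim.* Near $p$, the set $M=Z\setminus\Sigma$ is a $C^1$ manifold of dimension $m+1$, and $T_yM\to E$ as $y\to p$.

If $\dim S=m+1$, then $Z=S$ near $p$ by Lemma 1, and $T_pS=E$ by $(\ast)$. The claim follows.

If $\dim S=m$, then $S=\Sigma$ near $p$. By Lemma 1, near $p$ the set $M$ is a finite union of $(m+1)$-dimensional strata, each open in $Z$. Let $y_i=(z_i,w_i)\to p$ in one of them, with tangent planes converging to $\tau$. By (a), $\tau\supset T_p\Sigma$. By (3), the secants from $z_i/|z_i|\in\Sigma$ to $y_i$ converge to $\mathbb Rp$. So (b) gives $\tau\supset T_p\Sigma\oplus\mathbb Rp=E$. The dimensions agree, so $\tau=E$. This proves the claim.

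Choose a small open ball $V\subset E$ centred at $p$, and put
$$M_0=Z\cap Y\cap\operatorname{pr}^{-1}(V).$$
This set is open in $M$, and it is nonempty because $p\in\overline{Z\cap Y}$. By the claim, if $V$ is small enough, every tangent plane of $M_0$ is the graph of a linear map $E\to\mathbb R^3$ of norm at most 1.

Hence $\operatorname{pr}:M_0\to V\cap B$ is a local diffeomorphism. It is proper, since $Z$ is closed and $Y\to B$ is proper. As $V\cap B$ is convex, there is a $C^1$ section
$$\sigma:V\cap B\to Y,\qquad |D\sigma|\le2.$$

Take $z^0\in B$ close to $p$ and put $s=t(z^0)$. The disc of radius $s/16$ centred at $z^0$ and parallel to the $(z_1,z_2)$-plane lies in $V\cap B$. Apply Lemma 4(i), with $L=2$, to the restriction of $\sigma$ to this disc. It gives $s\ge c/4$. This is false when $z^0$ is close enough to $p$. ∎

**Proof of Theorem A.** Take $m=n-2$ and $k=t^{-4}$. Part (1) is Lemma 2.

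Consider any $C^1$ Whitney stratification of $A$. Its strata have dimension at most $m+2$, and those of dimension $m+2$ are open in $A$. So the union $Z$ of the remaining strata is closed. By $(\ast)$, $\Sigma\subset Z$.

By Proposition 5, some $p\in\Sigma$ lies outside $\overline{Z\cap Y}$. The fibre of $Y$ over a point $z\in B$ near $p$ therefore misses $Z$. Being connected, this circle lies in one component $T$ of a top-dimensional stratum. We have $T\subset Y$, and the circle generates $\pi_1(Y)$. So $\pi_1(T)$ surjects onto $\mathbb Z$. ∎

**Proof of Theorem B(1).** Take $m=j-1$ and $X=A^+$. This space is $A\cong S^{m+2}$ with one $(m+1)$-cell attached. The collapse map
$$q:A^+\to A^+/A=\overline B/\Sigma\cong S^{m+1}$$
therefore induces an isomorphism on $H_{m+1}$.

Let $Z$ be the support of a Whitney $(m+1)$-cycle. It suffices to show that $q|_Z$ is null-homotopic.

By Proposition 5 there is a small open ball $V\subset E$, centred on $\Sigma$, with $Z\cap Y\cap\operatorname{pr}^{-1}(V)=\emptyset$. Put $K=\Sigma\setminus V$, a closed $m$-disc. Then $Z$ is the union of the closed sets
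$$Z\cap\overline B\qquad\text{and}\qquad (Z\cap A)\setminus\operatorname{pr}^{-1}(V),$$
whose intersection lies in $K$.

Map the first set to $\overline B/K$ by the quotient map, and the second to the base point. This factors $q|_Z$ through $\overline B/K$, which is contractible. ∎

**Remark.** For each $\varepsilon>0$, the function $k=\varepsilon t^{-4}$ satisfies (1), so it gives a counterexample. At $\varepsilon=0$ the family of links is constant, and $A$ is the semialgebraic set $\{t\ge0,\ |w|=t^6,\ w_3=0\}$. That set has a Whitney triangulation by [Sh]. All these sets are homeomorphic by maps that are diffeomorphisms on strata. So Whitney triangulability depends on the embedding.

## 6. Leaves and cobordisms

In this section $m=2$, so $A\subset\mathbb R^6$ is a 4-sphere and $\Sigma$ is a 2-sphere.

Choose a smooth nondecreasing function $\varphi:\mathbb R\to\mathbb R$ with $\varphi(r+1)=\varphi(r)+1$ and $\varphi=0$ on $[-1/4,1/4]$. Put
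$$k(t)=4^{\,4\varphi(-\log_4t)},\qquad s_j=4^{-j}\quad(j\ge1).$$
Both $\varphi(r)-r$ and $\varphi'$ are bounded, so (1) holds. Since $\log_4(4/3)$ and $\log_4(5/4)$ are less than $1/4$, the function $k$ is constant on each interval $[3s_j/4,\,5s_j/4]$. Lemma 4(ii) therefore gives:

$(\dagger)$ *Fix $L\ge1$ and $\delta>0$. For all large $j$, there is no $C^1$ map $f$ from a disc of radius $\delta$ in $\mathbb R^2$ to $Y$ such that $\pi\circ f=\mathrm{id}$, $|Df|\le L$, and $t\circ f=s_j$ at the centre.*

Note that $\pi:T_p\Sigma\to\mathbb R^2$ is an isomorphism whenever $p_3\ne0$.

### 6.1 Proof of Theorem C

A trivialization as in (F) partitions an open subset $W$ of $A$, meeting $\Sigma$, into leaves. Each leaf is a $C^1$ surface, is closed in $W$, and lies in one stratum. The tangent plane at $y$ to the leaf through $y$ tends to $T_p\Sigma$ as $y\to p\in\Sigma\cap W$. We use only these properties.

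Choose $p\in\Sigma\cap W$ with $p_3\neq0$. There are $\varepsilon>0$ and $L\ge1$ such that:

- the compact set $Q=\{y\in A:|y-p|\le2\varepsilon\}$ lies in $W$;
- at each point of $Q$, the projection $\pi$ maps the tangent plane of the leaf isomorphically to $\mathbb R^2$, with inverse of norm at most $L$.

For large $j$, choose $y\in Y$ with $|y-p|<\varepsilon$ and $t(y)=s_j$. Let $\Lambda\subset Y$ be the leaf through $y$.

Every segment of length less than $\varepsilon/L$ starting at $\pi(y)$ lifts to a path in $\Lambda$ starting at $y$. Indeed, a partial lift has length less than $\varepsilon$, so it stays in the compact set $\Lambda\cap Q$, along which $\pi|_\Lambda$ is a local diffeomorphism.

These lifts form a $C^1$ section $f$ of $\pi|_\Lambda$ over the open disc of radius $\varepsilon/L$ about $\pi(y)$, with $|Df|\le L$. This contradicts $(\dagger)$. ∎

### 6.2 Proof of Theorem B(2)

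We recall the definitions of [G2]. A *Whitney $j$-chain* in $X$ is a compact Whitney stratified subset of dimension at most $j$, each of whose strata lies in a stratum of $X$, with orientations and integer multiplicities on its $j$-strata. The multiplicity of a $(j-1)$-stratum in the boundary is the signed sum of the multiplicities of the adjacent local sheets. Strata of multiplicity zero are disregarded when chains are compared.

A cobordism between cycles $\alpha_0$ and $\alpha_1$ is in particular a Whitney chain $\eta$ in $X\times\mathbb R$ with
$$\partial\eta=\alpha_1\times1-\alpha_0\times0 .$$

Orient $\Sigma$. For a Whitney 2-cycle $\alpha$ in $A$ and $x\in\Sigma$, let $\mu_\alpha(x)$ be the multiplicity of the 2-stratum of $\alpha$ containing $x$, or $0$ if there is none. We show that $\mu_\alpha$, up to sets of measure zero, is a cobordism invariant, and that it takes uncountably many values.

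**Step 1.** *Let $\eta$ be a Whitney 3-chain in $A\times\mathbb R$. Let $S\subset\Sigma\times\mathbb R$ be a 2-stratum and $T\subset Y\times\mathbb R$ a 3-stratum of $\eta$. Then the projection of $S\cap\overline T$ to $\Sigma$ has measure zero.*

Suppose not. By Sard's theorem, there is $q\in S\cap\overline T$ at which $S\to\Sigma$ is a local diffeomorphism, and whose image $p$ has $p_3\ne0$. Near $q$, the surface $S$ is then a graph over the coordinates $x=z'$. Subtracting the graph function from the other coordinates gives an ambient chart $(x,v)$ in which $S=\{v=0\}$.

By (a) and (b), every limit at $q$ of tangent planes of $T$ has the form $T_qS\oplus\mathbb R\,(0,\lim v/|v|)$. So near $q$ the map
$$(x,|v|):T\to\mathbb R^2\times(0,\infty)$$
is a local diffeomorphism whose inverse derivative is bounded. By Lemma 1, near $q$ the stratum $T$ is closed in the complement of $S$. Hence, within the chart, this map is proper over $O\times(0,\varepsilon)$, for a small disc $O$ centred at $x_0=x(q)$ and small $\varepsilon$. It therefore has a section.

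Project the section to $Y$. We obtain a continuous family of $C^1$ maps $f_\rho:O\to Y$, for $0<\rho<\varepsilon$, with $\pi\circ f_\rho=\mathrm{id}$ and uniformly bounded derivatives. The function $\rho\mapsto t(f_\rho(x_0))$ is positive and continuous, and tends to $0$ as $\rho\to0$. So it takes the value $s_j$ for all large $j$. This contradicts $(\dagger)$.

**Step 2.** *If $\eta$ is a cobordism from $\alpha_0$ to $\alpha_1$, then $\mu_{\alpha_0}=\mu_{\alpha_1}$ almost everywhere.*

For almost every $x\in\Sigma$, the line $x\times\mathbb R$ has the following properties:

- it misses all strata of dimension at most 1;
- it is transverse, within $\Sigma\times\mathbb R$, to the 2-strata;
- it misses all the sets $S\cap\overline T$ of Step 1.

Let $n(r)$ be the multiplicity of $\eta$ at $(x,r)$, relative to an orientation of $\Sigma\times\mathbb R$. This is a compactly supported step function. It can jump only where the line crosses a 2-stratum.

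At such a crossing, all adjacent 3-strata lie in $\Sigma\times\mathbb R$. So the jump is the signed multiplicity of $\partial\eta$ there. Up to one overall sign, the only jumps are therefore $\mu_{\alpha_0}(x)$ at $r=0$ and $-\mu_{\alpha_1}(x)$ at $r=1$. The jumps sum to zero, which proves Step 2.

**Step 3.** *Construction of cycles.*

For a unit vector $a\in\mathbb R^2$, put
$$H_a=\{z\in\Sigma:z'\cdot a>0\},\qquad P_a=\{z\in E:z'\cdot a=0\}.$$
The map $\Phi$ sends $P_a\cap B$ into the line $a^\perp$. Along this line, parametrized by arc length, solve
$$\dot u=-(u\cdot\dot G)\,G,$$
starting from a unit vector perpendicular to $G$. Then $u\cdot G=0$, $|u|=1$ and $|\dot u|\le C$ everywhere.

The graph $\Delta_a$ of $w(z)=t^6u(\Phi(z))$ over $P_a\cap B$ lies in $Y$. By (2), $|Dw|\le Ct$. So $\overline{\Delta_a}$ is a $C^1$ disc with boundary $P_a\cap\Sigma$.

The three smooth strata $H_a$, $P_a\cap\Sigma$ and $\Delta_a$ thus form a Whitney stratified 2-sphere. Suitably oriented, it is a cycle whose function $\mu$ is the indicator function of $H_a$. By Step 2, distinct vectors $a$ give distinct elements of $WH_2(A)$. ∎

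## 7. Dimension two: proof of Theorem D

We use Goresky's theorem [G1]: a compact Whitney stratified set has a triangulation in which each stratum is a union of open simplices. We also use two standard consequences of the Schoenflies theorem (see [Mo] and the appendix of [Ep]).

- **(S1)** Let $v$ be a point of a closed disc. Consider two systems of $n$ arcs issuing from $v$, each system lying in the interior and being disjoint apart from $v$. Then a homeomorphism of the disc fixing $v$ and the boundary carries one system onto the other, in some order.
- **(S2)** Finitely many disjoint, properly embedded open arcs in a smooth surface, smooth outside a compact set, can be made smooth by a compactly supported homeomorphism.

Let $X\subset\mathbb R^N$ have dimension at most 2, and take such a triangulation. Make each vertex a stratum; the stratification remains Whitney. Let $X^1$ be the union of the strata of dimension at most 1. Then $M=X\setminus X^1$ is a smooth surface.

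Call a smooth arc tending to a vertex $v$ *radial* if the angle between its tangent line at $y$ and the line $vy$ tends to zero as $y\to v$. This is condition (b) for the vertex and the arc.

It suffices to find a homeomorphism of $X$, fixing $X^1$, that makes every open edge in $M$ smooth and radial at both ends. Indeed, in every other incident pair of simplices, the larger simplex is open in a stratum, and condition (b) is inherited.

**Step 1: radial arcs.** Place a vertex $v$ at the origin, and put $r(y)=|y|$ and $\nu(y)=y/|y|$. Let $\delta(y)$ be the distance from $\nu(y)$ to the tangent space of the stratum through $y$. By (b), $\delta(y)\to0$ as $y\to0$. Work in a punctured ball that contains no vertex and in which $\delta+r<1/10$ on $X$.

For $y\in M$, let $\zeta_0(y)$ be the orthogonal projection of $\nu(y)$ to $T_yM$.

In the punctured ball, $X^1$ is a smooth curve $\Gamma$, closed as a subset. In a tubular neighbourhood $U$ of $\Gamma$, let $\bar y\in\Gamma$ be the point nearest to $y$, and put $\rho(y)=|y-\bar y|$. By (a) and (b), $\rho|_M$ is a submersion near $\Gamma$, and the line $T_yM\cap\ker d\rho$ tends to $T_x\Gamma$ as $y\to x\in\Gamma$. Let $\zeta_1(y)$ be the orthogonal projection of $\nu(y)$ to this line. After shrinking $U$, on $U\cap M$ we have
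$$|\zeta_1(y)-\nu(y)|\le\delta(\bar y)+r(y),\qquad r(\bar y)\le2r(y).$$

Choose a smooth function $\chi$ on the punctured ball, with values in $[0,1]$, supported in $U$ and equal to 1 near $\Gamma$. The field $\chi\zeta_1+(1-\chi)\zeta_0$ is within $1/5$ of $\nu$. Rescale it to a field $\zeta$ with $dr(\zeta)=1$. Then $\zeta$ is smooth, bounded and tangent to $M$, and $\zeta-\nu\to0$ at the origin.

A backward trajectory of $\zeta$ cannot converge to a point of $\Gamma$, because $\rho$ is constant along trajectories near $\Gamma$. So every backward trajectory continues in $M$ until $r\to0$, and is a radial arc. Distinct trajectories are disjoint.

**Step 2: moving the edges.** Shrink the stars of the vertices to disjoint small conical neighbourhoods $C_v$ on which Step 1 applies.

Each component $P$ of $C_v\setminus X^1$ is a cone on an open arc or on a circle, with the apex removed. Adding the apex, and in the first case two sides, gives a closed disc $\widehat P$. It maps to $X$, and the added points go to $X^1$. The edges lying in $M$ meet $P$ in finitely many cone lines, say $n$.

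Choose $r_0$ so small that $X\cap\{r\le r_0\}$ lies in the interior of $C_v$. The set $P\cap\{r=r_0\}$ is a nonempty 1-manifold. Choose $n$ points on it. Their backward trajectories are disjoint radial arcs in $P$. By (S1), a homeomorphism of $\widehat P$ fixing the boundary and the apex carries initial segments of the $n$ cone lines onto these arcs.

These homeomorphisms, extended by the identity, give a homeomorphism of $X$ fixing $X^1$. The edges in $M$ are now smooth and radial near their ends. Applying (S2) in $M$ makes them smooth everywhere without changing their ends. ∎
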